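# One patch of the surface determines a piecewise smooth isotropic elastic body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that displacements and tractions on an arbitrarily small boundary patch, at a single frequency, determine a piecewise smooth isotropic elastic body in $\mathbb R^n$, $n\ge3$. The data determine its shape, its cavities and interfaces, both Lamé parameters and, at nonzero frequency, the density. No analyticity, smallness, or assumption on the geometry of rays is needed. The main step shows that an operator transferring solutions from one elliptic system to another, if it is a differential operator on one side of a sphere, remains one across the sphere.

## 1. Introduction

Zhang [Zg] constructs the Rayleigh and Stoneley waves of an isotropic medium with variable coefficients, a curved free surface and curved interfaces. The basic inverse problem for this model is whether sources and receivers on a piece of the surface determine the medium below. We prove that they do.

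Throughout, $n\ge3$, $\nabla^su$ is the symmetric gradient, and
$$\sigma(u)=\lambda(\operatorname{div}u)I+2\mu\nabla^su,\qquad Lu=\operatorname{div}\sigma(u)+qu .$$
At frequency $\omega$ and density $\rho$ we have $q=\omega^2\rho$.

A *body* is a bounded connected Lipschitz domain $\Omega\subset\mathbb R^n$ with real $\lambda,\mu,\rho\in L^\infty(\Omega)$, extended by zero, such that:

- $\mu$, $n\lambda+2\mu$ and $\rho$ have positive lower bounds on $\Omega$.
- There is a closed set $Z$ of zero $(n-1)$-dimensional Hausdorff measure with the following property. Through each $x\notin Z$ passes a smooth hypersurface $\Sigma$ such that, near $x$, the coefficients are $C^\infty$ up to $\Sigma$ on each side. If $x\in\partial\Omega$, then $\Sigma=\partial\Omega$ near $x$.

The set $Z$ allows edges, corners and junctions of interfaces. Cavities are allowed.

Let $\Gamma\subset\partial\Omega$ be relatively open. Consider the pairs $(u|_\Gamma,\sigma(u)\mathbf n|_\Gamma)$, where $u\in H^1(\Omega)$ and $Lu=0$. The *free data* are the pairs for which the traction $\sigma(u)\mathbf n$ is supported in $\Gamma$. The *clamped data* are those for which $u|_{\partial\Omega}$ is supported in $\Gamma$. Away from eigenfrequencies these are the graphs of the local Neumann-to-Dirichlet and Dirichlet-to-Neumann maps.

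**Theorem 1.** *Let two bodies satisfy $\Omega_1\cap O_0=\Omega_2\cap O_0$ for some open ball $O_0$, with $\Gamma=\partial\Omega_j\cap O_0\ne\emptyset$. Suppose that for one $\omega^2\in\mathbb R$ they have the same free data, or the same clamped data, on $\Gamma$. Then $\Omega_1=\Omega_2$, and almost everywhere*
$$\lambda_1=\lambda_2,\qquad\mu_1=\mu_2,\qquad\omega^2\rho_1=\omega^2\rho_2 .$$

Taking a Laplace transform in time ($\omega^2=-1$), it follows that the traction-to-displacement map of the elastic wave equation on $(0,\infty)\times\Gamma$ determines $(\Omega,\lambda,\mu,\rho)$.

Theorem 1 rests on a statement with no boundary conditions. Write $\langle u,v\rangle=\int u\cdot v$, without conjugation. A *Green operator* for $L$ on an open set $N$ is a bounded operator $G$ on $L^2(N)$ with $LGf=f$ and $\langle Gf,g\rangle=\langle f,Gg\rangle$. We say that $G_1=G_2$ *on* $W$ if $(G_1f-G_2f)|_W=0$ for all $f\in L^2(W)$.

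**Theorem 2.** *Let $L_1,L_2$ have smooth, possibly complex, coefficients on a connected open set $N\subset\mathbb R^n$, with $\mu_j(\lambda_j+2\mu_j)\neq0$. If they have Green operators that agree on a nonempty open subset, then $(\lambda_1,\mu_1,q_1)=(\lambda_2,\mu_2,q_2)$ on $N$.*

### Best previous results

*Full boundary data.* For $n=3$, Nakamura–Uhlmann [NU1] and Eskin–Ralston [ER] proved static uniqueness when $\nabla\mu$ is small. In 2026, OpenAI [O1] and, independently, Diao–Durdiev [DD] removed the smallness. Diao–Dong–Durdiev–Zhou [DDDZ] added the density, at one frequency or in finite time, with $C^{16}$ Lamé parameters. These results use the entire boundary of a known domain and allow no interfaces.

*Partial data at one frequency.* Known results assume constant $\mu$ [IUY], piecewise constant coefficients [BFV, CHN], or special structure such as quasianalyticity [CJLT], or they concern the density alone [JWY].

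*Microlocal methods in the time domain.* These give local recovery [SUV], the density [Zh], and piecewise smooth media [CHKU, BHKU], under convexity or foliation conditions on the wave speeds.

*Laplacians.* The one-patch problem was solved by OpenAI for smooth metrics [O2] and for unitary connections [O3]. These results do not cover elasticity. Its principal symbol is not scalar, and elastic data do not directly give the Cauchy data of its standard reductions to systems with principal part $\Delta$ (see [DD]).

To my knowledge, Theorem 1 is new already for smooth coefficients in a known domain in $\mathbb R^3$. It is also new with full data when there are interfaces or when $n\ge4$. We do not address stability, finite regularity, or finite observation time.

### Method and credit

Continuing the equality of Green functions goes back to [LU] in the analytic category. In the smooth scalar case, [O2] does this by transferring local solutions and localizing the transfer on shrinking spheres. It compares degree-raising and degree-lowering operators on spherical harmonics, as in tensor tomography [PSU]. We share these two ideas, but use no result of [O1–O3].

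Our implementation has three parts. An exact graded basis of solutions (§2) turns the transfer into a hierarchy of differential inequalities. A Carleman estimate for the hierarchy (§3) shows that the transfer has finite order, for arbitrary non-self-adjoint systems (§4). An algebraic argument then shows that a finite-order transfer between Lamé systems is the identity (§5). Interfaces are crossed in §6.

## 2. Solutions attached to harmonic polynomials

An operator is of *Laplace type* if it has the form $P=\Delta+\mathcal M$, where $\mathcal M=\sum M_j\partial_j+M_0$ has smooth square matrix coefficients. It is *$\epsilon$-small* if these coefficients are supported in $B_5=B(0,5)$ and have $C^2$ norm at most $\epsilon$. In §§2–4, constants may depend on $n$ and the sizes of the matrices, but never on the degree $m$.

For $s\in\{-\frac12,\frac12,\frac32,\dots\}$ let $\mathcal W_s$ be the space of $u\in H^2_{loc}(\mathbb R^n\setminus0)$ with $\|\nabla^ju\|_{s-j}<\infty$ for $j\le2$, where
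$$\|f\|_s^2=\int|w|^{-2s-n}|f(w)|^2dw .$$
Use the Fourier transform in $\log|w|$ and spherical harmonics of degree $l$. Then $|w|^{2-s}\Delta|w|^s$ becomes multiplication by
$$(s+i\xi-l)(s+i\xi+l+n-2).$$
The first factor has modulus at least $\frac12$, and the second at least $c(1+|s|+|\xi|+l)$. So $\Delta$ is an isomorphism from $\mathcal W_s$ onto $\{\|f\|_{s-2}<\infty\}$, and its inverse satisfies (1) below.

Let $P$ be $\epsilon$-small and $|x|\le3$. Let $P_x=\Delta+\mathcal M_x$ be $P$ written in the variable $w=y-x$. Since $|w|\le8$ on the support of $\mathcal M_x$,
$$\|\mathcal M_xu\|_{s-2}\le C\epsilon(\|\nabla u\|_{s-1}+\|u\|_s).$$
For small $\epsilon$, a Neumann series gives an inverse $R_s=R_{x,s}$ of $P_x$, smooth in $x$, with
$$(1+|s|)\|R_sf\|_s+\|\nabla R_sf\|_{s-1}\le C\|f\|_{s-2}\tag{1}$$
uniformly in $s$ and $x$.

**Lemma 3.** *Let $P$ be of Laplace type near $x_0$. Take concentric balls $B^1,B^2,B^3$ of radii $r_1<r_2<r_3$ in a sufficiently small neighbourhood of $x_0$, and let $0<\theta<\log(r_3/r_2)/\log(r_3/r_1)$. There is $C$ such that all solutions of $Pu=0$ in $B^3$ satisfy*
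$$\|u\|_{L^2(B^2)}\le C\|u\|_{L^2(B^1)}^\theta\|u\|_{L^2(B^3)}^{1-\theta}.$$

*Proof.* Rescale $B^3$ to the unit ball and cut off the coefficients outside it, so that $P$ is $\epsilon$-small. Take $r_1'<r_1$ and $r_3'<r_3$ close to $r_1$ and $r_3$. Apply (1) to $P(\chi u)$, where $\chi$ is an annular cutoff with gradient supported in $\{r_1'<|w|<r_1\}\cup\{r_3'<|w|<r_3\}$. Interior estimates give
$$\|u\|_{L^2(B^2)}\le C(r_2/r_1')^s\|u\|_{L^2(B^1)}+C(r_2/r_3')^s\|u\|_{L^2(B^3)}.$$
Optimize in $s$. ∎

In particular, a solution on a connected open set that vanishes on an open subset is zero.

Let $\mathcal H_m$ be the space of homogeneous harmonic polynomials of degree $m$ in $w$, with values in $\mathbb C$, vectors or matrices as needed. Give it the Hermitian norm
$$|p|^2=\nu_m\|p\|_S^2,\qquad \|p\|_S=\|p\|_{L^2(S^{n-1})},\qquad\nu_m=2m+n-2 .$$
Put $A_j=\partial/\partial w_j:\mathcal H_m\to\mathcal H_{m-1}$.

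**Lemma 4.** *Let $P$ be $\epsilon$-small, with $\epsilon$ small enough. For $x\in B_3$ and $p\in\mathcal H_m$ there is a unique solution $U_x[p]$ of $PU=0$ on $\mathbb R^n$ such that $U_x[p](x+w)$ is $p(w)+O(|w|^{m+1})$ at $0$ and $O(|w|^m)$ at infinity. It is smooth in $x$, and*
$$\|U_x[p]\|_{L^2(B(x,r))}\le C_rr^m|p|,\qquad \partial_{x_j}U_x[p]=U_x[C_j(x)p]-U_x[A_jp].\tag{2}$$
*Here $C_j(x):\mathcal H_m\to\mathcal H_m$ is linear and smooth in $x$, with $\|C_j\|+\|\nabla_xC_j\|\le C\epsilon$.*

*Proof.* Put $\hat U[p]=p-R_{m+1/2}\mathcal M_xp$ and $U_x[p](y)=\hat U[p](y-x)$. We have $\|\mathcal M_xp\|_{m-3/2}\le C\epsilon(m+1)\|p\|_S$, so (1) gives
$$(m+1)\|\hat U[p]-p\|_{m+1/2}+\|\nabla(\hat U[p]-p)\|_{m-1/2}\le C\epsilon(m+1)\|p\|_S.\tag{3}$$
This proves the bound in (2).

Suppose $\Phi\in\mathcal W_{m-1/2}+\mathcal W_{m+1/2}$ solves $P_x\Phi=0$ away from $0$. Then $\Phi$ is $H^1$ near $0$, so the singularity is removable and $\Phi$ is smooth. The weights force $\Phi=O(|w|^m)$ at $0$. They force the same at infinity, where $\Phi$ is harmonic. The Taylor term $p'$ of degree $m$ is harmonic by the equation, and $\Phi-p'\in\mathcal W_{m+1/2}$. Hence $\Phi=\hat U[p']$. This applies to $\hat U[p]$ itself and to any solution with the stated asymptotics, which proves existence and uniqueness. Joint smoothness in $(x,w)$ follows from elliptic regularity.

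Let $g_j=(\partial_j\mathcal M)_x\hat U[p]$, where $\partial_j$ acts on the coefficients. Differentiating $P_x\hat U[p]=0$ gives
$$\partial_{x_j}\hat U[p]=-R_{m+1/2}\,g_j,\qquad \partial_{w_j}\hat U[p]-\hat U[A_jp]=-R_{m-1/2}\,g_j .$$
In the second identity the left side is $O(|w|^m)$ at $0$ and $O(|w|^{m-1})$ at infinity, so it does lie in $\mathcal W_{m-1/2}$. By the previous paragraph,
$$\Phi_j:=(R_{m-1/2}-R_{m+1/2})g_j=\hat U[C_jp]$$
for some $C_jp\in\mathcal H_m$. The $x_j$-derivative at fixed $y$ is $\partial_{x_j}-\partial_{w_j}$, so the identity in (2) follows.

By (3) and (1), both $g_j$ and $\partial_{x_i}g_j$ are at most $C\epsilon(m+1)\|p\|_S$ in the norms $\|\cdot\|_{m-3/2}$ and $\|\cdot\|_{m-5/2}$. Write $[f]=\||w|^{-m}f\|_{L^2(1<|w|<2)}$. From (1) and $\partial_{x_i}R_s=-R_s(\partial_i\mathcal M)_xR_s$ we get
$$[\Phi_j]+[\partial_{x_i}\Phi_j]+[\partial_{x_i}\hat U[p]]\le C\epsilon\|p\|_S.$$
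By (3), $[\hat U[p']]\ge c\|p'\|_S$ for all $p'\in\mathcal H_m$. This bounds $C_j$. It also bounds $\partial_iC_j$, because $\hat U[(\partial_iC_j)p]=\partial_{x_i}\Phi_j-(\partial_{x_i}\hat U)[C_jp]$. ∎

**Expansions.** Let $U$ be a formal power series solution at $x$. Its lowest nonzero Taylor term is harmonic. We can therefore choose $J_m(x)U\in\mathcal H_m$ successively so that
$$U-\sum_{m\le M}U_x[J_m(x)U]=O(|y-x|^{M+1})\quad\text{for every }M.\tag{4}$$
By this recursion, $J_m$ is given by a differential operator of order at most $m$ with smooth coefficients. We draw two conclusions.

- Every formal solution agrees to any prescribed order with a global solution of polynomial growth.
- If $U$ is a global solution of growth $O(|y|^M)$, the left side of (4) is zero, by the uniqueness in Lemma 4.

## 3. The Carleman estimate

For $p\in\mathcal H_m$ and $p'\in\mathcal H_{m+1}$, the divergence theorem gives $(A_jp',p)=\nu_m\nu_{m+1}\int_{S^{n-1}}p'w_j\bar p$. Hence, on $\mathcal H_m$,
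$$A_j^*=\nu_mw_j-|w|^2\partial_{w_j},\qquad[A_i,A_j^*]=\nu_m\delta_{ij}+2(w_j\partial_{w_i}-w_i\partial_{w_j}),$$
$$\sum A_j^*A_j=m\nu_{m-1},\qquad\sum A_jA_j^*=m\nu_{m-1}+n\nu_m\asymp(m+1)^2.\tag{5}$$

For $\mathbf p=(p_1,\dots,p_n)\in\mathcal H_m^n$ put $\Theta(\mathbf p)=\sum_{i,j}([A_i,A_j^*]p_i,p_j)$. If $m=0$, then $\Theta(\mathbf p)=\nu_0|\mathbf p|^2$. If $m\ge1$, the formulas above give
$$\Theta(\mathbf p)=\nu_m|\mathbf p|^2+\frac2{\nu_{m-1}}\Big(\Big|\sum A_ip_i\Big|^2-\sum_{i,j}(A_jp_i,A_ip_j)\Big).$$
By Cauchy–Schwarz and (5), the last sum has modulus at most $m\nu_{m-1}|\mathbf p|^2$. Since $\nu_m\ge2m$,
$$\frac2{\nu_m}\Big|\sum A_ip_i\Big|^2\le\Theta(\mathbf p)\le C(m+1)|\mathbf p|^2.\tag{6}$$
For $f\in C_c^\infty(\mathbb R^n_x;\mathcal H_m)$, the part of the commutator that is antisymmetric in $i,j$ integrates to zero. Thus
$$\int\Theta(\nabla_xf)\,dx=\nu_m\|\nabla_xf\|^2.\tag{7}$$

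Given $\delta\in(0,\frac13]$, call a real $h\in C^\infty(\overline{B_3})$ *admissible* if
$$h\ge-3,\qquad\nabla^2h\ge\delta^2I,\qquad|\partial^\alpha h|\le10\,(\delta e^{h/3})^{|\alpha|}\quad(1\le|\alpha|\le4).$$
We also use weights $\gamma_m=\beta_0\cdots\beta_m$, where
$$1=\beta_0\ge\beta_1\ge\dots\ge\tfrac12,\qquad\beta_m^2\le(1+\nu_m^{-1})\beta_{m+1}^2.\tag{8}$$

**Proposition 5.** *There are $\delta$ and $C$, depending only on $n$, with the following property. For every admissible $h$, all weights (8), and every finite sequence $a_m\in C_c^\infty(B_3;\mathcal H_m)$, with $a_{-1}=0$,*
$$\sum_{m\ge0}\gamma_m^2\int e^{2mh}\big(|\nabla a_m|^2+|a_m|^2+m^2|a_{m-1}|^2\big)\le C\sum_{m\ge0}\gamma_m^2\int e^{2mh}\Big|\Delta a_m+2\sum_jA_j^*\partial_ja_{m-1}\Big|^2 .$$

*Proof.* Until $\delta$ is fixed, constants are independent of it. Put $h_j=\partial_jh$ and
$$b=\delta e^{h/3},\qquad u_m=\gamma_me^{mh}a_m,\qquad v_m=e^hu_m,\qquad\Delta_k=e^{kh}\Delta e^{-kh},$$
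$$E_m=|\nabla u_m|+(m+1)b|u_m|,\qquad\mathcal N=\sum_m(m+1)\int e^{4h/3}E_m^2 .$$
On $\mathcal H_m$-valued functions define
$$X_+=\sum A_j^*\big(\partial_j-(m+1)h_j\big),\qquad X_-=\sum A_j\big(\partial_j+(m+1)h_j\big).$$
Set
$$F_m=\Delta_mu_m+2\beta_mX_+v_{m-1},\qquad\tilde F_m=\Delta_{-m}u_m-2\beta_{m+1}X_-v_{m+1}.$$
The sum on the right of the proposition is $\sum\|F_m\|^2$. Expanding the squares gives
$$\sum\|F_m\|^2\ge\sum\big(\|F_m\|^2-\|\tilde F_m\|^2\big)=\mathrm I+\mathrm{II}+\mathrm{III},$$
where
$$\begin{aligned}
\mathrm I&=4\sum\big(\beta_{m+1}^2\|X_+v_m\|^2-\beta_m^2\|X_-v_m\|^2\big),\\
\mathrm{II}&=\sum\big([\Delta_{-m},\Delta_m]u_m,u_m\big),\\
\mathrm{III}&=4\operatorname{Re}\sum\beta_{m+1}\big\{(\Delta_{m+1}u_{m+1},X_+v_m)+(X_-v_{m+1},\Delta_{-m}u_m)\big\}.
\end{aligned}$$

*The positive term I.* Fix $m$ and write $v=v_m$, $k=m+1$, $d_j=\partial_j-kh_j$, and $\mathbf p=(\nabla+k\nabla h)v$. Then $p_j=-d_j^*v$ and $[d_i^*,d_j]=2kh_{ij}$. In $\|X_+v\|^2=\sum(A_iA_j^*d_i^*d_jv,v)$, commute first $d_i^*,d_j$ and then $A_i,A_j^*$. This gives the identity
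$$\|X_+v\|^2=\|X_-v\|^2+\int\Theta(\mathbf p)+2k\sum_{i,j}\int h_{ij}(A_j^*v,A_i^*v).$$
By (8) and (6),
$$(\beta_m^2-\beta_{m+1}^2)\|X_-v\|^2\le\tfrac12\beta_{m+1}^2\int\Theta(\mathbf p).$$
By convexity of $h$ and (5), the $m$th term of I is therefore at least
$$c\int\Theta(\mathbf p)+c\,\delta^2k^3\|v\|^2.\tag{9}$$

Let $\psi=e^{-1-h/3}\le1$. Then $\nabla(\psi v)=\psi\mathbf p-(k+\frac13)\psi v\nabla h$ and $\psi|\nabla h|\le C\delta$. Since $\Theta\ge0$ pointwise, (7) and (6) give
$$\nu_m\|\nabla(\psi v)\|^2\le2\int\Theta(\mathbf p)+C\delta^2k^3\|v\|^2.$$
Also $e^{2h/3}E_m\le C|\nabla(\psi v)|+C\delta k|v|$. With (9) this yields $\mathrm I\ge c\,\mathcal N$.

*The term II.* Say that a monomial in derivatives of $h$ has weight $l$ if it contains $l$ derivatives in total. For $l\le4$ it is $O(b^l)$.

The commutator $[\Delta_{-m},\Delta_m]$ is a fixed linear combination of terms $m^a c(x)\partial^\alpha$, with $c$ of weight $4-|\alpha|$. Here $a+|\alpha|\le3$ because the top terms cancel, and $a\ge1$ because the commutator vanishes at $m=0$. Integrating by parts once when $|\alpha|=2$, we obtain
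$$|\mathrm{II}|\le C\sum(m+1)\int b^2E_m^2\le C\delta\mathcal N.$$

*The term III.* After integration by parts, the expression in braces is $\sum_j(e^hK_jA_ju_{m+1},u_m)$, where
$$K_j=\Delta_{m-1}\big(\partial_j+(m+3)h_j\big)-\big(\partial_j+(m+1)h_j\big)\Delta_{m+1}.$$
This is a fixed combination of terms $m^ac(x)\partial^\alpha$ with $c$ of weight $3-|\alpha|$. The terms with $a+|\alpha|=3$ cancel, so $a+|\alpha|\le2$. Integrate by parts once when $|\alpha|=2$, and use $\|A_j\|\le C(m+1)$. Since $be^h=\delta e^{4h/3}$,
$$|\mathrm{III}|\le C\sum(m+1)\int be^hE_mE_{m+1}\le C\delta\mathcal N.$$

Now fix $\delta$ so small that $\sum\|F_m\|^2\ge c\,\mathcal N$. To finish, note that
$$\gamma_me^{mh}(|\nabla a_m|+|a_m|)\le C\delta^{-1}E_m,\qquad m\gamma_me^{mh}|a_{m-1}|\le\delta^{-1}e^{2h/3}E_{m-1}.\qquad∎$$

## 4. Transfer operators have finite order

**Proposition 6.** *There are $\eta_0,\epsilon_0>0$, depending only on $n$ and the sizes of the systems, with the following property. Let $P,Q$ be $\epsilon_0$-small and $0<2r_0<\eta_0$. Let $T$ be a linear map from solutions of $QU=0$ on $\mathbb R^n$ to solutions of $Pv=0$ on $\mathcal O=\{r_0<|x|<3\}$. Assume:*

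*(a) on each compact subset of $\mathcal O$, the $L^2$ norm of $TU$ is at most $C\|U\|_{L^2(B_5)}$;*

*(b) on each compact subset of $\{r_0<|x|<2r_0\}$, it is at most $C\|U\|_{L^2(B_{\eta_0})}$;*

*(c) on $\{1<|x|<3\}$, $T$ is given by a differential operator of some order $m_0$.*

*Then there is a differential operator $D$ with smooth coefficients on $\{\frac12<|x|<2\}$ such that $TU=DU$ there for every solution $U$ of polynomial growth.*

*Proof.* **Step 1: the hierarchy.** Let $U_x[p]$ be the solutions of Lemma 4 for $Q$. Define the *symbol* of $T$ by
$$a_m(x)p=(TU_x[p])(x),\qquad p\in\mathcal H_m.$$
It is smooth in $x$, by (a) and elliptic regularity. By (2), the symbol of $\partial_jT$ is
$$\partial_ja_m-a_mC_j+a_{m-1}A_j.\tag{10}$$
Identify $a_m(x)$ with a matrix-valued element of $\mathcal H_m$, using the bilinear form $\nu_m\int_{S^{n-1}}pp'$. Then $a_{m-1}A_j$ becomes $A_j^*a_{m-1}$. Apply (10) twice, and use $PT=0$ and $\sum A_j^2=0$. This gives
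$$\Big|\Delta a_m+2\sum A_j^*\partial_ja_{m-1}\Big|\le C\epsilon_0\big(|\nabla a_m|+|a_m|+m|a_{m-1}|\big),\tag{11}$$
with $C$ independent of $T$. Fix $\epsilon_0$ so small that Proposition 5 absorbs the right side. From now on constants may depend on $T$.

By (a), (2), (10) and interior estimates, $|a_m|+|\nabla a_m|\le C9^m$ on compact subsets of $\mathcal O$. By (b), the bound improves to $C(3\eta_0)^m$ on compact subsets of $\{r_0<|x|<2r_0\}$. By (c), $a_m=0$ on $\{|x|>1\}$ for $m>m_0$.

Take $\chi\in C_c^\infty(\mathcal O)$ equal to $1$ on $\{\frac32r_0\le|x|\le2\}$. Then $\tilde a_m=\chi a_m$ satisfies (11) with an additional term $f_m\ge0$ on the right, supported in $\operatorname{supp}\nabla\chi$. On $B_{\eta_0}$ we have $f_m\le C(4\eta_0)^m$. Outside $B_{\eta_0}$, $f_m=0$ for $m>m_0+1$.

**Step 2: improving convergence.** Call $h$ *good* if it is admissible and $e^h\le(8\eta_0)^{-1}$ on $B_{\eta_0}$. Put
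$$S(h)=\sum_m\int e^{2mh}\big(|\nabla\tilde a_m|^2+|\tilde a_m|^2\big).$$
We claim that if $h$ is good and $S(h-\frac12)<\infty$, then
$$S(h)\le C\sum_m\int e^{2mh}f_m^2\le C\big(1+e^{2(m_0+1)\max h}\big),\tag{12}$$
with $C$ independent of $h$.

The second inequality follows from the bounds on $f_m$. For the first, let $\beta_m=1$ for $m\le M$, and then let $\beta_m$ decrease as fast as (8) permits. Since $\sum\nu_m^{-1}=\infty$, it reaches $\frac12$. Thus $\gamma_m\le C_M2^{-m}$.

Apply Proposition 5 to $(\tilde a_m)_{m\le M'}$ and absorb the right side of (11). The truncation produces one extra term, of degree $M'+1$. It is at most
$$C_{M,h}(M'+1)^2(e^{1/2}/2)^{2M'}S(h-\tfrac12),$$
which tends to zero as $M'\to\infty$. Letting $M'\to\infty$ and then $M\to\infty$ proves (12).

Consequently, finiteness of $S$ propagates along any path of good weights that is continuous in the supremum norm, and (12) holds along the path.

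**Step 3: a path of weights.** The weight $h^0=\frac12\delta^2|x|^2-3$ is admissible, and $S(h^0)<\infty$ because $9e^{\max h^0}<1$. For $t\ge2$ put
$$\Lambda_t(s)=\int_1^te^{\tau s}d\tau,\qquad h_t(x)=c_1+3\log\Lambda_t\big(|x|^2-\tfrac19\big).$$
The function $\log\Lambda_t$ is convex with derivative at least $1$, so $\nabla^2h_t\ge6I$.

For $s\ge-\frac19$, let $\tau_*=t$ if $s\ge0$ and $\tau_*=\min(t,1/|s|)$ if $s<0$. Then $\tau_*\ge2$, $\Lambda_t\ge\tau_*/(2e)$, and $\Lambda_t^{(j)}\le C_j\tau_*^j\Lambda_t$. Hence
$$|\partial^\alpha h_t|\le C\Lambda_t^{|\alpha|}=Ce^{|\alpha|(h_t-c_1)/3},\qquad1\le|\alpha|\le4,$$
uniformly in $t$. For a large $c_1=c_1(n)$, all $h_t$ are therefore admissible. So are the weights $h^0+c$ for $0\le c\le c_1$, and the weights on the segment from $h^0+c_1$ to $h_2$.

On $B_{1/4}$ we have $\Lambda_t(|x|^2-\frac19)\le144/7$, so all these weights are at most $c_1+10$ there. With $\eta_0=e^{-c_1-10}/8$ they are all good. Thus (12) holds for every $h_t$.

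**Step 4: conclusion.** We have $\max h_t\le30t+C$, and $h_t\ge t/3-C$ on $\{|x|\ge\frac12\}$. Letting $t\to\infty$ in (12) gives $a_m=0$ on $\{\frac12<|x|<2\}$ for $m>m_1:=90(m_0+1)$. By the expansion (4), the operator $D=\sum_{m\le m_1}a_mJ_m$ has the required property. ∎

## 5. Proof of Theorem 2

### 5.1 Two reductions

These are variants of reductions in [AITY, ER]. With $\vartheta=\operatorname{div}u$,
$$Lu=\mu\Delta u+(\lambda+\mu)\nabla\vartheta+\vartheta\nabla\lambda+2(\nabla^su)\nabla\mu+qu.\tag{13}$$
Also $\operatorname{div}Lu=(\lambda+2\mu)\Delta\vartheta+2\nabla\mu\cdot\Delta u$, up to terms of order at most one in $(u,\vartheta)$. Eliminate $\Delta u$ from this expression using (13). We obtain an operator $P$ of Laplace type such that
$$Lu=0\ \Longrightarrow\ P(u,\operatorname{div}u)=0.$$
By interior estimates, Lemma 3 and unique continuation therefore hold for $L$.

Next write $u=\phi+\nabla f$ and put
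$$\mathcal F=\mu\Delta f+(\lambda+\mu)\vartheta+2\nabla\mu\cdot\nabla f=(\lambda+2\mu)\Delta f+(\lambda+\mu)\operatorname{div}\phi+2\nabla\mu\cdot\nabla f.$$
By (13), $Lu=\nabla\mathcal F+\mu\Delta\phi-2(\Delta f)\nabla\mu$, up to terms of order at most one in $(\phi,f)$. Hence there is an operator $Q$ of Laplace type such that
$$Q(\phi,f)=0\iff Lu=0\text{ and }\mathcal F=0.\tag{14}$$

### 5.2 Local transfer

Symmetry of $G_j$ gives $G_jL_j\psi=\psi$ for $\psi\in C_c^\infty(N)$. So if $G_1=G_2$ on a ball $W$, then $L_1=L_2$ on $W$.

Let $V$ be the component containing $W$ of the interior of the set where the coefficients agree. For $f\in L^2(W)$, unique continuation gives $G_1f=G_2f$ on $V$. Symmetry and a second use of unique continuation give $G_1=G_2$ on $V$.

Suppose $V\ne N$. Then there is a ball $B'\subset V$ with a point $x_0\in\partial B'\cap\partial V\cap N$. Let $\mathbf e$ be the inner unit normal of $B'$ at $x_0$. We show that the coefficients agree near $x_0$, which is a contradiction.

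**Lemma 7.** *There is $\kappa=\kappa(n)\in(0,\frac1{64})$ such that the following holds for all small $\ell$. For each $u\in L^2(B(x_0,\ell))$ with $L_2u=0$ there is a unique solution $\mathcal Tu$ of $L_1\mathcal Tu=0$ on $B(x_0,4\kappa\ell)$ that equals $u$ on the part of this ball in $B'$. Moreover $\|\mathcal Tu\|_{L^2}\le C_\ell\|u\|_{L^2}$. The same holds with the indices exchanged.*

*Proof.* We use quantitative Runge approximation, following [RS]. Choose coordinates with $x_0=0$ and $\ell=1$. Let $B''=B(\mathbf e/2,\frac18)\subset B'$, and let $\chi\in C_c^\infty(B_{3/4})$ equal $1$ on $B_{1/2}$.

For $g\in L^2(B_{1/4})$ we have $\langle u,g\rangle=\langle[L_2,\chi]u,G_2g\rangle$. Apply Lemma 3 to $G_2g$ along chains of balls in $B_1\setminus\overline{B_{1/4}}$. This gives $\theta=\theta(n)\in(0,1)$ such that, with $K=(1-\theta)/\theta$ and any $t\ge1$,
$$|\langle u,g\rangle|\le C\|u\|\,\|G_2g\|_{L^2(B'')}^\theta\|g\|^{1-\theta}\le C\|u\|\big(t^K\|G_2g\|_{L^2(B'')}+t^{-1}\|g\|\big).$$
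By Hahn–Banach and symmetry, there is $f_t\in L^2(B'')$ with
$$\|f_t\|\le Ct^K\|u\|,\qquad\|u-G_2f_t\|_{L^2(B_{1/4})}\le Ct^{-1}\|u\|.$$

The function $z_k=G_1(f_{2^{k+1}}-f_{2^k})$ solves $L_1z_k=0$ in $B_{1/4}$ and has norm at most $C2^{kK}\|u\|$. Since $G_1=G_2$ on $B'$, its norm on $B'\cap B_{1/4}$ is at most $C2^{-k}\|u\|$.

Apply Lemma 3 with centre $\mathbf e/16$ and radii $\frac1{16}$, $\frac1{16}+4\kappa$, $\frac18$. For small $\kappa=\kappa(n)$, the exponent $\theta'$ can be chosen with $\theta'>K(1-\theta')$. Then $\sum z_k$ converges geometrically in $L^2(B_{4\kappa})$. Put $\mathcal Tu=\lim G_1f_{2^k}$. Uniqueness, and hence linearity, follows from unique continuation. ∎

### 5.3 The transfer is a differential operator

Take $\eta_0,\epsilon_0$ from Proposition 6 for systems of size $n+1$. Put
$$\eta=\kappa^2\eta_0/8,\qquad x_1=x_0+\eta\ell\,\mathbf e,\qquad \mathcal B_r=B(x_1,r\ell).$$
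Then $\mathcal B_\eta\subset B'$ and $x_0\in\partial\mathcal B_\eta$. For $\eta/\kappa\le r\le1$, Lemma 7 at scale $r\ell/2$ transfers solutions on $\mathcal B_r$ to solutions on $\mathcal B_{\kappa r}$, without changing them on $\mathcal B_\eta$.

As in [DKSU], we use an inversion. The map $\iota(z)=x_1+\eta\ell z/|z|^2$ sends $\{|z|=\eta/r\}$ to $\partial\mathcal B_r$. The Kelvin transform $v\mapsto|z|^{2-n}v\circ\iota$ takes $P_1$ and $Q_2$ to systems of Laplace type. Their lower-order coefficients are $O(\ell)$ in $C^2$ on $\{\eta/4\le|z|\le5\}$. Cut these coefficients off, leaving them unchanged on $\{\eta/2\le|z|\le4\}$. Fix $\ell$ so small that the resulting operators $\tilde P,\tilde Q$ are $\epsilon_0$-small.

Let $\tilde QU=0$ on $\mathbb R^n$. Undoing the Kelvin transform gives $(\phi,f)$, and hence a solution $u=\phi+\nabla f$ of $L_2u=0$, on $\mathcal B_2\setminus\overline{\mathcal B_{\eta/4}}$. Let $\chi$ be a cutoff supported in this shell and equal to $1$ near $\overline{\mathcal B_1}\setminus\mathcal B_{\eta/3}$. Write
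$$L_2(\chi u)=g_0+g_1,\qquad\operatorname{supp}g_0\subset\mathcal B_{\eta/3},\quad\operatorname{supp}g_1\subset\mathcal B_2\setminus\overline{\mathcal B_1}.$$
Then $\chi u=G_2g_0+G_2g_1$. Define
$$v=G_1g_0+\mathcal T(G_2g_1)\quad\text{on }\mathcal B_\kappa\setminus\overline{\mathcal B_{\eta/3}}.$$
We have $L_1v=0$, and $v=u$ on $\mathcal B_\eta\setminus\overline{\mathcal B_{\eta/3}}$. Let $TU$ be the Kelvin transform of $(v,\operatorname{div}v)$. With $r_0=\eta/\kappa$, it satisfies (a) and (c) of Proposition 6.

For (b) we must bound $v$ on $\mathcal B_\kappa\setminus\mathcal B_{\kappa/2}$. The term $\mathcal T(G_2g_1)$ involves only $U$ on $\{|z|\le\eta\}$. To bound $G_1g_0$, let $g\in L^2(\mathcal B_\kappa\setminus\mathcal B_{\kappa/2})$. The $L_1$-solution $G_1g$ on $\mathcal B_{\kappa/2}$ transfers to an $L_2$-solution $y$ on $\mathcal B_{\kappa^2/2}$, with $\|y\|\le C\|g\|$. Take $\chi'\in C_c^\infty(\mathcal B_{\kappa^2/2})$ equal to $1$ on $\mathcal B_{\kappa^2/4}$. Since $\langle L_2(\chi'\chi u),y\rangle=0$,
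$$\langle G_1g_0,g\rangle=\langle g_0,G_1g\rangle=\langle g_0,y\rangle=-\langle[L_2,\chi']u,y\rangle.$$
The last expression involves only $U$ on $\{|z|\le4\eta/\kappa^2=\eta_0/2\}$. Interior estimates now give (b).

We apply Proposition 6 and return to the original coordinates. Let $O$ be a small ball about $x_0$, and put $O'=O\cap\mathcal B_\eta$. Let $\mathcal U$ be the space of triples $\mathbf u=(u,\vartheta,f)$ on $O$, with $\vartheta=\operatorname{div}u$, that come from solutions $U$ of polynomial growth. Since $\phi=u-\nabla f$, we have proved the following.

> There is a differential operator $D$ on $O$ such that, for all $\mathbf u\in\mathcal U$, $D\mathbf u=(v,\operatorname{div}v)$, where $L_1v=0$ on $O$ and $v=u$ on $O'$.

### 5.4 The order is zero

The triples in $\mathcal U$ solve a system $\hat P\mathbf u=0$ of Laplace type, consisting of $P_2(u,\vartheta)=0$ and $\mathcal F/\mu_2=0$.

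**Lemma 8.** *Let $x\in O$, and let $u_k,\vartheta_k,f_k\in\mathcal H_k$ with $\operatorname{div}u_k=0$. Then some $\mathbf u\in\mathcal U$ satisfies $\mathbf u(x+w)=(u_k,\vartheta_k,f_k)(w)+O(|w|^{k+1})$.*

*Proof.* By (4) and (14), it suffices to find formal solutions. A system of Laplace type has formal solutions with any harmonic leading term, because $\Delta$ is surjective on homogeneous polynomials.

For $(0,0,f_k)$, take $u=0$ and solve $\mathcal F=0$ for $f$.

For $(0,\vartheta_k,0)$, solve $Q_2(\phi,f)=0$ with leading term $(\phi_{k+1},0)$ of degree $k+1$. Then $u=O(|w|^{k+1})$, and $\mathcal F=0$ gives
$$\vartheta=\frac{\mu_2}{\lambda_2+2\mu_2}(x)\operatorname{div}\phi_{k+1}+O(|w|^{k+1}).$$
By (5), the divergence maps harmonic vector fields of degree $k+1$ onto $\mathcal H_k$.

For $(u_k,0,0)$, solve $Q_2(\phi,f)=0$ with leading term $(u_k,0)$. Since $\operatorname{div}u_k=0$ and $\mathcal F=0$, the term $f_{k+1}$ of $f$ is harmonic. Subtract a solution with leading term $(0,f_{k+1})$. Now $f=O(|w|^{k+2})$, $u=u_k+O(|w|^{k+1})$ and $\vartheta=O(|w|^k)$. The term of degree $k$ in $\vartheta$ is harmonic because $\hat P\mathbf u=0$, and the previous case removes it. ∎

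Call $\zeta\in\mathbb C^n\setminus0$ *null* if $\zeta\cdot\zeta=0$, and put
$$\mathsf E_\zeta=\{(a,b,c)\in\mathbb C^n\times\mathbb C\times\mathbb C:\zeta\cdot a=0\}.$$
Apply Lemma 8 to $(\zeta\cdot w)^k(a,b,c)$. This gives:

> $(*)$ If an operator of order at most $k$ annihilates $\mathcal U$ near $x$, then its symbol of degree $k$ at $(x,\zeta)$ vanishes on $\mathsf E_\zeta$ for every null $\zeta$.

Here symbols are obtained by replacing $\partial$ with $\zeta$.

Choose $D$ of least order $k$ among the operators on $O$ with the given action on $\mathcal U$. Let $s(x,\zeta)$ be its principal symbol, and suppose $k\ge1$. On $O'$ we have $D\mathbf u=(u,\vartheta)$, so $s|_{\mathsf E_\zeta}=0$ there by $(*)$.

The operator $P_1D-D\hat P$ annihilates $\mathcal U$ and has order at most $k+1$. Let $M_1(\zeta)$ and $\hat M(\zeta)$ be the symbols of the first-order parts of $P_1$ and $\hat P$. By $(*)$,
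$$2\zeta\cdot\nabla_xs+M_1(\zeta)s-s\hat M(\zeta)=0\quad\text{on }\mathsf E_\zeta.\tag{15}$$
By (13), the first component of $\hat M(\zeta)(a,b,c)$ is
$$\mu_2^{-1}\big((\lambda_2+\mu_2)b\,\zeta+(\zeta\cdot\nabla\mu_2)a+(a\cdot\nabla\mu_2)\zeta\big).$$
So $\hat M(\zeta)$ preserves $\mathsf E_\zeta$.

Thus (15) is a closed linear Cauchy–Riemann system for $s|_{\mathsf E_\zeta}$ on each disc $O\cap(x+\operatorname{span}_{\mathbb R}\{\operatorname{Re}\zeta,\operatorname{Im}\zeta\})$. Carleman's theorem [C] says that a solution of $|\bar\partial F|\le C|F|$ on a plane domain that vanishes on an open subset is zero. Hence $s|_{\mathsf E_\zeta}=0$ on every such disc that meets $O'$.

For fixed $x\in O$, this covers a nonempty open set of null $\zeta$. For a row $(s_1,\dots,s_{n+2})$ of $s$, vanishing on $\mathsf E_\zeta$ means
$$s_{n+1}=s_{n+2}=0,\qquad s_i\zeta_j=s_j\zeta_i\quad(i,j\le n).$$
The polynomial $\zeta\cdot\zeta$ is irreducible for $n\ge3$. So these identities hold modulo $\zeta\cdot\zeta$, at every $x\in O$.

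Setting $\zeta_1=0$ shows that $\zeta_2^2+\dots+\zeta_n^2$ divides $\zeta_2s_1|_{\zeta_1=0}$, and hence divides $s_1|_{\zeta_1=0}$. Therefore $s_1\equiv\zeta_1\pi$ for some polynomial $\pi$, and then $s_j\equiv\zeta_j\pi$ for all $j\le n$. Collecting the rows,
$$s(x,\zeta)(a,b,c)=(\zeta\cdot\zeta)\,s'(x,\zeta)(a,b,c)+\pi(x,\zeta)\,\zeta\cdot a,$$
with $s'$ and $\pi$ homogeneous of degrees $k-2$ and $k-1$. They can be chosen smooth in $x$, by fixing a linear right inverse on the finite-dimensional space of such symbols.

Subtract $s'(x,\partial)\hat P\mathbf u+\pi(x,\partial)(\operatorname{div}u-\vartheta)$ from $D\mathbf u$. This lowers the order without changing the action on $\mathcal U$, a contradiction. So $k=0$.

### 5.5 The transfer is the identity

We now have $v=Hu+\vartheta\,\mathbf h+f\,\mathbf h'$, with a smooth matrix $H$ and smooth vectors $\mathbf h,\mathbf h'$. Moreover $\operatorname{div}v$ is also of order zero in $\mathbf u$. By $(*)$,
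$$\zeta\cdot(Ha+b\mathbf h+c\mathbf h')=0\quad\text{on }\mathsf E_\zeta.$$
So $\mathbf h=\mathbf h'=0$, and every null vector is an eigenvector of $H^T$. The null cone is irreducible and spans $\mathbb C^n$, so $H$ is scalar. Thus $v=\alpha u$, with $\alpha=1$ on $O'$. Shrink $O$ so that $\alpha\ne0$.

Put $\alpha'=\alpha\mu_1/\mu_2$. The expression $L_1(\alpha u)-\alpha'L_2u$ vanishes on $\mathcal U$. It equals $(\alpha\lambda_1-\alpha'\lambda_2)\nabla\vartheta$ plus terms of order at most one in $u$. By $(*)$, $\alpha\lambda_1=\alpha'\lambda_2$. Lemma 8 with $k=0,1$ shows that the 1-jet of $u$ at a point is arbitrary. Hence $L_1\alpha=\alpha'L_2$ as operators.

Transposing gives $\alpha L_1=L_2\alpha'$, so the function $\alpha\alpha'$ commutes with $L_2$. If $\mathbf g$ is its gradient, the symbol of the commutator is
$$2\mu_2(\xi\cdot\mathbf g)I+(\lambda_2+\mu_2)(\xi\otimes\mathbf g+\mathbf g\otimes\xi).$$
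The second term has rank at most $2<n$, so $\mathbf g=0$. Thus $\alpha\alpha'=1$, $L_2=\alpha L_1\alpha$, and $(\lambda_2,\mu_2)=\alpha^2(\lambda_1,\mu_1)$.

With $g=\nabla\alpha$, the identity $L_2=\alpha L_1\alpha$ says that for every $u$,
$$\operatorname{div}\big(\lambda_1(g\cdot u)I+\mu_1(u\otimes g+g\otimes u)\big)-\sigma_1(u)g=(q_2/\alpha-\alpha q_1)u.$$
The first-order symbol of the left side is $(\lambda_1-\mu_1)(\xi\otimes g-g\otimes\xi)$. Hence $X:=\mu_1g=\lambda_1g$.

Taking $u$ constant now shows that $\nabla^sX$ is a scalar multiple of $I$. So $X$ is a conformal Killing field, and for $n\ge3$ such a field is a polynomial of degree at most two. It vanishes on $O'$, and therefore on $O$. Thus $\alpha=1$ and $L_1=L_2$ on $O$. This proves Theorem 2. ∎

## 6. Proof of Theorem 1

### 6.1 Green operators

Unique continuation holds in every connected open subset of a body. Indeed, removing $Z$ does not disconnect such a set. Also, a weak solution that vanishes on one side of an interface solves the system whose coefficients are extended smoothly from the other side.

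Choose a small ball $O_1\Subset O_0$ centred on $\Gamma\setminus(Z_1\cup Z_2)$. Put $\tilde\Omega_j=\Omega_j\cup O_1$, and fill $W=O_1\setminus\overline{\Omega_j}$ with the absorbing material $\lambda=\mu=1$, $q=i$. Add the rim $\Gamma\cap\partial O_1$ to $Z_j$. Let $\mathcal V_j=H^1(\tilde\Omega_j)$ in the free case and $\mathcal V_j=H_0^1(\tilde\Omega_j)$ in the clamped case. Set
$$\mathcal E_j(u,\psi)=\int_{\tilde\Omega_j}\lambda_j\operatorname{div}u\operatorname{div}\psi+2\mu_j\nabla^su:\nabla^s\psi-q_ju\cdot\psi.$$

By Korn's inequality, this form defines a Fredholm operator $\mathcal V_j\to\mathcal V_j^*$ of index zero. If $u$ is in its kernel, then $\operatorname{Im}\mathcal E_j(u,\bar u)=0$ gives $u=0$ on $W$, and so $u=0$. We obtain a symmetric operator $G_j:\mathcal V_j^*\to\mathcal V_j$ with $\mathcal E_j(G_jf,\psi)=-\langle f,\psi\rangle$.

For $f\in L^2(W)$, the restriction of $G_2f$ to $\Omega_2$ contributes a pair to the data. Replace it by a solution in $\Omega_1$ with the same pair, and keep $G_2f$ on $W$. The glued function solves the problem that defines $G_1f$. Thus $G_1=G_2$ on $W$.

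Consider the points of $\tilde\Omega_1\cap\tilde\Omega_2$ near which $(\lambda_j,\mu_j,q_j)$ agree almost everywhere. Let $V$ be the component of this open set that contains $W$. As in §5.2, $G_1=G_2$ on $V$.

### 6.2 Crossing an interface

**Lemma 9.** *Let $x_0\in\tilde\Omega_2\setminus(Z_1\cup Z_2)$. Suppose that near $x_0$ the coefficients of both bodies are smooth up to each side of one smooth hypersurface $\Sigma\ni x_0$, and that one side lies in $V$. Then $x_0\in V$.*

*Proof.* Let $O\Subset\tilde\Omega_2$ be a small ball about $x_0$, with sides $O^-\subset V$ and $O^+$. Since $L^2(O^-)$ is dense in $H^1(O^-)^*$,
$$G_1f=G_2f\ \text{ on }O^-\quad\text{for all }f\in H^1(O^-)^*.\tag{16}$$
We first determine Taylor series on $\Sigma$ by boundary layers, as in [NU2, DDDZ].

*Boundary layers.* Use normal coordinates $(y,t)$, with $t>0$ in $O^+$ and unit normal $\mathbf n=\nabla t$. Choose a real function $\varphi$ on $\Sigma$ with $|\nabla_\Sigma\varphi|=1$. Then $\zeta(y)=i\nabla_\Sigma\varphi-\mathbf n$ is null and $|\zeta|^2=2$.

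The principal part $L^0$, with coefficients frozen at $y$ from the side $O^+$, has the solutions
$$u^a(z)=e^{\zeta\cdot z}\Big(a+\frac{\lambda+\mu}{\lambda+3\mu}(\zeta\cdot a)\,s\,\zeta\Big),\qquad s=\mathbf n\cdot z,\tag{17}$$
for which
$$\operatorname{div}u^a=\frac{2\mu}{\lambda+3\mu}(\zeta\cdot a)e^{\zeta\cdot z}.$$

Given $a\in C_c^\infty(\Sigma\cap O;\mathbb C^n)$, there are approximate solutions in $O^+$ of the form
$$e^{\tau(i\varphi(y)-t)}\sum_{l\le M}\tau^{-l}a_l(y,\tau t),$$
cut off in $t$. Here $a_0$ is the bracket in (17), and each $a_l$ is polynomial in $s=\tau t$. To find $a_l$ one solves $L^0(e^{-s}a_l)=e^{-s}\times(\text{a known polynomial in }s)$. This can be done smoothly in $y$, because
$$L^0\big((\lambda+2\mu)\Delta-(\lambda+\mu)\nabla\operatorname{div}\big)=\mu(\lambda+2\mu)\Delta^2,$$
and here $\Delta=\partial_s^2-1$ is surjective on $e^{-s}\mathbb C[s]$. Below, $\approx$ denotes equality up to an arbitrarily high power of $\tau^{-1}$, obtained by taking $M$ large.

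*Equality of Taylor series.* Suppose first that $x_0\in\tilde\Omega_1$. Let $\psi_1$ be such a layer for $L_1$. Let $\psi_2$ be the layer for $L_2$ with data $(-\varphi,\bar a)$. Extend both to $O^-$ by even reflection, and put $f_j=-\mathcal E_j(\psi_j,\cdot)$, so that $\psi_j=G_jf_j$.

Integration by parts in $O^+$ gives $f_j\approx f_j'$, where $f_j'\in H^1(O^-)^*$ is bounded by a fixed power of $\tau$. By (16) and symmetry,
$$\langle f_1,\psi_2\rangle\approx\langle f_1',G_2f_2'\rangle=\langle f_2',G_1f_1'\rangle\approx\langle f_2,\psi_1\rangle.$$
Hence
$$(\mathcal E_1-\mathcal E_2)(\psi_1,\psi_2)\approx0,\tag{18}$$
and the left side is an integral over $O^+$.

Suppose inductively that
$$\big(\lambda_1-\lambda_2,\ \mu_1-\mu_2,\ t^2(q_1-q_2)\big)=t^k\big(\dot\lambda,\dot\mu,\dot q\big)(y)+O(t^{k+1}).$$
This holds for $k=0$, and $\dot q=0$ when $k<2$. Multiply (18) by $\tau^{k-1}$ and let $\tau\to\infty$. Since $a$ may be multiplied by any cutoff, we get at each $y$
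$$\int_0^\infty s^k\Big(\dot\lambda\operatorname{div}u_1^a\,\overline{\operatorname{div}u_2^a}+2\dot\mu\,\nabla^su_1^a:\overline{\nabla^su_2^a}-s^{-2}\dot q\,u_1^a\cdot\overline{u_2^a}\Big)ds=0.$$
If $\zeta\cdot a=0$, the bracket equals
$$e^{-2s}\big(\dot\mu\,(2|a|^2+|\bar\zeta\cdot a|^2)-s^{-2}\dot q\,|a|^2\big).$$
Take first a real $a\neq0$ with $\zeta\cdot a=0$, and then $a=\zeta$. The coefficients of $\dot\mu$ are $2|a|^2$ and $4|a|^2$ respectively, so $\dot\mu=\dot q=0$. Taking $\zeta\cdot a\ne0$ then gives $\dot\lambda=0$. By induction, the coefficients have the same Taylor series on $\Sigma$ from the side $O^+$.

*The case $x_0\in\partial\tilde\Omega_1$ cannot occur.* In this case $O^+$ lies outside the first body. For free data, take both $\psi_1$ and $\psi_2$ to be layers for $L_2$. The derivation of (18) is unchanged, with the coefficients of the first body equal to zero on $O^+$. The step $k=0$ gives $\mu_2=0$, which is impossible.

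For clamped data, $\psi_2\approx G_2f_2'=G_1f_2'$ in $H^1(O^-)$. The last function has zero trace on $\Sigma$. This is impossible too, since the $L^2$ norm of the trace of $\psi_2$ tends to $\|a\|_{L^2}$.

*Crossing.* Shrink $O$ so that $W\not\subset\overline O$ and the coefficients of the first body extend smoothly from $O^+$ to $\overline O$. The extension can be chosen to keep the positivity conditions and the constant value of $\operatorname{Im}q$. In both bodies, replace the coefficients on $O^-$ by this extension. Both modified bodies are smooth in $O$. By §6.1 they have Green operators $G_j'$.

The two forms change by the same form $\mathcal D$, an integral over $O^-$. For $f\in L^2(O^-)$, the function $u=G_2'f$ equals $G_2f'$, where $f'=f+\mathcal D(u,\cdot)\in H^1(O^-)^*$. By (16), $G_1f'=u$ on $O^-$, and therefore $G_1f'=G_1'f$. Thus $G_1'=G_2'$ on $O^-$.

Theorem 2 on $O$ shows that the coefficients agree on $O^+$. Hence $x_0\in V$. ∎

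### 6.3 Conclusion

Let $Y=\partial V\cap\tilde\Omega_2$ and $Z=Z_1\cup Z_2$. Near a point of $Y\setminus Z$, let $\Sigma_1,\Sigma_2$ be the hypersurfaces given by the definition of a body.

By Theorem 2, a connected open set in this neighbourhood that avoids $\Sigma_1\cup\Sigma_2$ and meets $V$ lies in $V$. So locally $Y\subset\Sigma_1\cup\Sigma_2$. By the same observation and Lemma 9, $Y$ contains no point near which $\Sigma_1\cup\Sigma_2$ is a single smooth hypersurface.

Thus $Y$ lies locally in the relative boundary of $\Sigma_1\cap\Sigma_2$ in $\Sigma_1$. This is a closed nowhere dense subset of a hypersurface. Such a set has zero volume and disconnects no connected open set, and the same is true of $Z$.

It follows that $\tilde\Omega_2\setminus(Z\cup Y)$ is connected and has full measure in $\tilde\Omega_2$. It meets $V$ and avoids $\partial V$, so it lies in $V$. By symmetry, $V$ also has full measure in $\tilde\Omega_1$.

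The two Lipschitz domains therefore have the same closure, so they coincide. Hence $\Omega_1=\Omega_2$, and $(\lambda_j,\mu_j,q_j)$ agree almost everywhere. ∎

## References

[AITY] D. D. Ang, M. Ikehata, D. D. Trong, M. Yamamoto, *Unique continuation for a stationary isotropic Lamé system with variable coefficients*, Comm. PDE 23 (1998).

[BFV] E. Beretta, E. Francini, S. Vessella, *Uniqueness and Lipschitz stability for the identification of Lamé parameters from boundary measurements*, arXiv:1303.2443.

[BHKU] S. Bhattacharyya, M. V. de Hoop, V. Katsnelson, G. Uhlmann, *Recovery of piecewise smooth density and Lamé parameters from high-frequency exterior Cauchy data*, arXiv:2203.08735.

[C] T. Carleman, *Sur un problème d'unicité pour les systèmes d'équations aux dérivées partielles à deux variables indépendantes*, Ark. Mat. Astr. Fys. 26B (1939).

[CHKU] P. Caday, M. V. de Hoop, V. Katsnelson, G. Uhlmann, *Recovery of discontinuous Lamé parameters from local dynamic boundary data*, arXiv:1903.05553.

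[CHN] C. I. Cârstea, N. Honda, G. Nakamura, *Uniqueness in the inverse boundary value problem for piecewise homogeneous anisotropic elasticity*, SIAM J. Math. Anal. 50 (2018).

[CJLT] L. Chen, Y. Jiang, H. Liu, L. Tao, *On an inverse boundary problem in elastodynamics*, arXiv:2609.20134.

[DD] H. Diao, U. Durdiev, *Unique determination of the Lamé parameters in three dimensions*, arXiv:2610.14741.

[DDDZ] H. Diao, Y. Dong, U. Durdiev, W. Zhou, *Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity*, arXiv:2611.07642.

[DKSU] D. Dos Santos Ferreira, C. Kenig, J. Sjöstrand, G. Uhlmann, *On the linearized local Calderón problem*, Math. Res. Lett. 16 (2009).

[ER] G. Eskin, J. Ralston, *On the inverse boundary value problem for linear isotropic elasticity*, Inverse Problems 18 (2002).

[IUY] O. Imanuvilov, G. Uhlmann, M. Yamamoto, *On uniqueness of Lamé coefficients from partial Cauchy data in three dimensions*, Inverse Problems 28 (2012).

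[JWY] Y. Jia, C. Wu, J. Yang, *Inverse density problem for linear elasticity: uniqueness from local measurements on a partially accessible boundary*, arXiv:2607.00639.

[LU] M. Lassas, G. Uhlmann, *On determining a Riemannian manifold from the Dirichlet-to-Neumann map*, Ann. Sci. ÉNS 34 (2001).

[NU1] G. Nakamura, G. Uhlmann, *Global uniqueness for an inverse boundary problem arising in elasticity*, Invent. Math. 118 (1994); erratum, 152 (2003).

[NU2] G. Nakamura, G. Uhlmann, *Inverse problems at the boundary for an elastic medium*, SIAM J. Math. Anal. 26 (1995).

[O1] OpenAI, *Global uniqueness for the smooth isotropic elasticity inverse problem*, preprint (2026), github.com/openai/math.

[O2] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint (2026), ibid.

[O3] OpenAI, *Determination of a metric and a unitary connection from one boundary patch*, preprint (2026), ibid.

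[PSU] G. Paternain, M. Salo, G. Uhlmann, *Invariant distributions, Beurling transforms and tensor tomography in higher dimensions*, Math. Ann. 363 (2015).

[RS] A. Rüland, M. Salo, *Quantitative Runge approximation and inverse problems*, IMRN (2019).

[SUV] P. Stefanov, G. Uhlmann, A. Vasy, *Local recovery of the compressional and shear speeds from the hyperbolic DN map*, arXiv:1702.08141.

[Zg] Y. Zhang, *Rayleigh and Stoneley waves in linear elasticity*, arXiv:2007.14563.

[Zh] J. Zhai, *Determination of the density in the linear elastic wave equation*, arXiv:2503.12825.
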